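\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Theorem}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Remark}[Def]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\gb}{\bar g}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[$L^\infty$ stability of symmetric spaces]{A classification of the symmetric spaces of noncompact type which are stable in $L^\infty$ under Ricci flow}
\author{Claude}
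\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E20, 53C35, 42B37}
\keywords{Ricci flow; symmetric spaces; tent spaces; heat kernels.}

\begin{abstract}
We determine the Einstein symmetric spaces of noncompact type for which the normalised Ricci flow is stable under uniformly small perturbations without decay at infinity. Stability fails exactly when the space splits off the product of a hyperbolic plane with a real or complex hyperbolic space. The positive part is proved in tent spaces defined by the heat kernel.
\end{abstract}

\maketitle

\section{Introduction}

Bamler proved in \cite{B1} that an Einstein symmetric space of noncompact type is stable under the normalised Ricci flow for all uniformly small perturbations, provided that none of its de Rham factors is a real or complex hyperbolic space. For $\Hy^n$, $n\ge3$, and $\C\Hy^k$, $k\ge2$, he required the perturbation to be the sum of a term decaying like the inverse of the distance and a term in $L^q$, $q<\infty$. This improved on \cite{LY,SSS}. Without decay the flow need not return to the symmetric metric, because of the Einstein deformations in \cite{GL,Biq}. He asked whether it still exists for all time (\cite{B1}, Question 1.5). Closed and finite volume real hyperbolic manifolds are treated in \cite{Ye,B2}, with a threshold depending on the manifold. See also \cite{Wu,BGIM,JVP}. We know of no published result for non-decaying perturbations of $\C\Hy^k$, or of products with a hyperbolic factor.

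We settle the stability question for all Einstein symmetric spaces of noncompact type. The answer is not determined by the factors taken one at a time. Every irreducible space is stable, which gives the long-time existence asked for by Bamler. So is every product without a two-dimensional factor, and so is $\Hy^2\times SL_3(\R)/SO(3)$. But $\Hy^2\times\Hy^2$, $\Hy^2\times\Hy^n$ and $\Hy^2\times\C\Hy^k$ are unstable. On suitable quotients of these spaces, arbitrarily small perturbations make a closed geodesic arbitrarily short.

Hyperbolic factors give the linearised flow modes which do not decay, so the quadratic terms have to be summed over all time. On $\R^n$, Koch and Lamm \cite{KL} did this with the Carleson measure norms of Koch and Tataru \cite{KT}, and Bamler \cite{B2} carried their method over to cusps. We follow the strategy of Auscher and Frey \cite{AF}, who replaced the energy argument in \cite{KT} by a splitting of the Duhamel operator. The part of the forcing which is only in the tent space $T^{\infty,1}$ enters one explicit term, and the other terms are bounded on $T^{\infty,2}$ by the decay of their kernels. For us the explicit term is a scalar heat flow. To arrive at it, we make a nonlinear change of unknown, as is done in a different way in \cite{B2}. For a factor $\Hy^2$ the new unknown is the Bers embedding \cite{Bers}.

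Let $(X,\gb)$ be a simply connected symmetric space of noncompact type with $\Ric_{\gb}=-\lambda\gb$. The normalised Ricci--DeTurck flow is
\begin{equation}\tag{RDT}\label{RDT}
\partial_tg=\mathcal D(g):=-2(\Ric_g+\lambda g)+\Lie_Wg,\qquad W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij}).
\end{equation}
Pulling back by the flow of $-W$ gives the normalised Ricci flow. For $h=g-\gb$, the equation reads (see \cite{Shi})
\begin{equation}\label{heq}
\partial_th+Lh=\mathcal N(h):=(g^{ij}-\gb^{ij})\nabla_i\nabla_jh+B(h)(\nabla h,\nabla h)+B_0(h)(h,h).
\end{equation}
Here $\nabla$ is the connection of $\gb$, the coefficients $B,B_0$ are smooth in $h$ and parallel, and $L=\nabla^*\nabla-2\Ro$ is the Einstein operator, with the sign convention $\Ro\gb=\Ric_{\gb}$.

\section{The classification}

\begin{Def}
We call $X$ stable if there are $\eps_0,C>0$ with the following property. For every complete manifold $(M,\gb)$ with universal cover $X$ and every smooth metric $g_0$ on $M$ with $\norm{g_0-\gb}_\infty\le\eps_0$, the flow \eqref{RDT} has a solution on $[0,\infty)$ with $g(0)=g_0$ and
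\[
\sup_{t\ge0}\norm{g(t)-\gb}_\infty\le C\norm{g_0-\gb}_\infty .
\]
\end{Def}

We use the following standard local theory (\cite{Shi,Simon}; see also \cite{B1}, Section 2). Its constants do not depend on $M$.
\begin{itemize}
\item[(L1)] If $\norm{g_0-\gb}_\infty$ is small, there is a solution on $[0,2]$ with $|h|\lesssim\norm{g_0-\gb}_\infty$.
\item[(L2)] If a solution has $|h|$ small on $[t-1,t]$, then $|\nabla^jh(t)|\lesssim_j\sup_{[t-1,t]}\norm h_\infty$. If all derivatives of $g_0$ are bounded, the derivatives of such a solution are bounded up to the initial time.
\end{itemize}

Our tent spaces depend on a time $t_*\ge1$ and on a factor $X_*$ of $X$, both fixed in the proof. Let $P_\tau=e^{\tau\Delta_*}$ be the scalar heat semigroup in the variables of $X_*$.

\begin{Def}
For $p=1,2$ and $F$ on $[0,t_*]\times X$, set
\[
\norm F_{T^{\infty,p}}=\sup_{0<t\le t_*}\Big\|\int_0^tP_{t-s}|F(s)|^p\,ds\Big\|_\infty^{1/p}.
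\]
The mass of a kernel $J$ on $X$ is $\sup_z\int|J(z,z')|\,dz'$. A scalar kernel is invariant if it is preserved by the identity component of the isometry group. A family $(J_\tau)_{\tau>0}$ is damped if its mass is $\lesssim\tau^{-1/2}e^{-c\tau}$ for some $c>0$, and $|J_\tau|\le q_\tau$ with $q_\tau$ invariant and of mass $\lesssim1+\tau^{-1/2}$.
\end{Def}

\begin{Remark}
The norms are those of \cite{AF}, with the parabolic box replaced by the backward heat kernel. A damped family need not have an invariant majorant of decaying mass.
\end{Remark}

\begin{Theorem}\label{main}
The space $X$ is unstable if it has two distinct de Rham factors, one homothetic to $\Hy^2$ and the other homothetic to $\Hy^n$, $n\ge2$, or to $\C\Hy^k$, $k\ge2$. In all other cases $X$ is stable.
\end{Theorem}

\begin{proof}
Instability is proved in Section \ref{sec:inst}. In the remaining cases, $X=Z\times Y$ or $X=\Hy^2\times Y$. Here $Y$ has no real or complex hyperbolic factor, and $Z=Z_1\times\dots\times Z_m$ is a product of real or complex hyperbolic spaces of dimension at least $3$. Either of $Y,Z$ may be a point. Constants depend only on $X$.

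\medskip\noindent\textbf{Step 1} (Reduction to an a priori estimate).
Let $\eps=\norm{g_0-\gb}_\infty$. Take the solution given by (L1), lift it to $X$, and shift time by $1$. Suppose that it has been continued up to time $t_*\ge1$, and put
\[
\delta=\eps+\sup_{0\le t\le t_*}\norm{h(t)}_\infty .
\]
By (L2), all derivatives of $h$ are $O(\eps)$ on $[0,1]$, and $O(\delta)$ on $[0,t_*]$ if $\delta$ is small. In each case we shall define a function $\vartheta\ge0$, which is $O(\eps)$ on $[0,1]$ and $O(\delta)$ on $[0,t_*]$. With $\varrho=\norm\vartheta_{T^{\infty,2}}$, we prove that
\begin{equation}\label{apriori}
\delta+\varrho\lesssim\eps+(\delta+\varrho)^2
\end{equation}
whenever $\delta+\varrho$ is small. Now $\delta+\varrho$ is continuous in $t_*$ and is $O(\eps)$ for $t_*=1$. Hence it remains $O(\eps)$, and (L1) continues the solution for all time.

\medskip\noindent\textbf{Step 2} (The case $X=Z\times Y$). We take $X_*=X$.

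\smallskip\noindent\textbf{Step 2(i)} (Change of unknown).
Each $Z_j$ is a solvable Lie group with a left-invariant orthonormal frame, described in Section \ref{sec:tech}. Let $D$ be the connection which makes these frames parallel and equals $\nabla$ along $Y$, and let $\Delta=-D^*D$. Let $e_a$ run over the frame fields tangent to the horospheres of the $Z_j$. They act on tensors through $D$. Then
\begin{equation}\label{Lframe}
L=-\Delta-2\sum_a\Gamma_ae_a+V,
\end{equation}
where the $\Gamma_a$ are constant and $V$ is symmetric and $D$-parallel. Each $Z_j$ has a space $\ft_j\subset\ker V$ of constant tensors, the cusp deformations. Let $\Pi$ be the orthogonal projection onto $\ft=\bigoplus\ft_j$, and $\Pi^\perp=1-\Pi$.

Lemma \ref{structure} provides a pointwise change of unknown $g=\Theta(u)$, with $|u|\simeq|h|$, such that small constants $u\in\ft$ are stationary solutions. With $\vartheta=|\Pi^\perp u|+|Du|+|D^2u|$, the flow becomes
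\begin{equation}\label{ueq}
\begin{gathered}
\partial_tu+Lu=F+G+\sum_ae_aH^a,\\
\Pi G=0,\qquad|F|\lesssim\vartheta^2,\qquad|G|+|H^a|\lesssim|u|\,\vartheta .
\end{gathered}
\end{equation}

\smallskip\noindent\textbf{Step 2(ii)} (Splitting of the Duhamel operator).
We have $u=U+U_1+U_2$, where
\begin{align*}
U(t)&=P_t\Pi u(0)+\int_0^tP_{t-s}\Pi F\,ds,\\
U_1(t)&=e^{-tL}\Pi^\perp u(0)+\int_0^te^{-(t-s)L}\Big(\Pi^\perp F+G+\sum_ae_aH^a\Big)ds,\\
U_2(t)&=2\int_0^te^{-(t-s)L}\sum_a\Gamma_ae_aU\,ds .
\end{align*}
Indeed, $U$ takes values in $\ft$, so that $(\partial_t+L)U=\Pi F-2\sum\Gamma_ae_aU$ by \eqref{Lframe}.

Since $\norm F_{T^{\infty,1}}\lesssim\varrho^2$, Lemma \ref{tent}(c) and the gradient estimate for the heat equation on unit time intervals give
\begin{equation}\label{Uest}
\norm U_\infty+\norm{DU}_{T^{\infty,2}}\lesssim\eps+\varrho^2,\qquad\norm{DU}_\infty\lesssim\eps+\varrho^2+\delta^2 .
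\end{equation}
By Lemma \ref{kernels}(c), the families $e^{-\tau L}\Pi^\perp$ and $e^{-\tau L}e_a$ are damped, and the first has mass $\lesssim e^{-c\tau}$. As $|F|+|G|+|H^a|\lesssim\delta\vartheta$, Lemma \ref{tent}(b) gives
\[
\norm{U_1}_\infty\lesssim\eps+\delta^2,\qquad\norm{U_1}_{T^{\infty,2}}\lesssim\eps+\delta\varrho .
\]
For $U_2$ we use Lemma \ref{algebra}. For each $a$, either $\Gamma_a\ft\subset\ft^\perp$, or $e_a$ is a constant multiple of a commutator $[e_{a'},e_{a''}]$. Hence
\[
\sum\Gamma_ae_aU=G'+\sum e_aH'^a,\qquad\Pi G'=0,\qquad|G'|+|H'^a|\lesssim|DU|.
\]
Lemma \ref{tent}(b) and \eqref{Uest} yield
\[
\norm{U_2}_\infty\lesssim\eps+\varrho^2+\delta^2,\qquad\norm{U_2}_{T^{\infty,2}}\lesssim\eps+\varrho^2 .
\]
This proves the bound for $\delta$ in \eqref{apriori}.

\smallskip\noindent\textbf{Step 2(iii)} (The bound for $\varrho$).
Let $t\ge1$ and $\Omega=(t-1,t)\times B(z,2)$. Let $\bar U\in\ft$ be the mean of $U$ on $\Omega$. It is a small stationary solution, so $u-\bar U$ solves a linear parabolic system whose coefficients have bounded derivatives. Interior estimates and the parabolic Poincar\'e inequality for $U$ give
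\[
\vartheta(t,z)^2\lesssim\iint_\Omega|u-\bar U|^2\lesssim\iint_\Omega|U_1|^2+|U_2|^2+|DU|^2+|F|^2 .
\]
By Lemma \ref{tent}(a), $\varrho\lesssim\eps+\delta\varrho+\varrho^2$. This completes \eqref{apriori}.

\medskip\noindent\textbf{Step 3} (The case $X=\Hy^2\times Y$).
We normalise $\lambda=1$ and take $X_*=Y$. Points are written $z=(x,y)$. Let $\gamma(t,y)$ be the metric induced by $g(t)$ on $\Hy^2\times\{y\}$. Write $h=h'+w$, where $h'=\gamma-\gb_{\Hy^2}$ and $w$ consists of the mixed block and the $YY$ block. Put
\[
\omega=(d^Y\gamma,w),\qquad\vartheta_0=\sum_{j\le2}|\nabla^j\omega|,\qquad\vartheta(t,z)=\sup_{B(z,1)}\vartheta_0(t).
\]
Let $L_2$ be the Einstein operator of $\Hy^2$. Let $\Pi_B$ be the Bergman projection onto trace-free, divergence-free tensors, acting in $x$.

\smallskip\noindent\textbf{Step 3(i)} (Damped components).
Product metrics $\gamma+\gb_Y$ remain products under \eqref{RDT}. So the $w$ components of $\mathcal N(h)$ vanish wherever $\vartheta_0=0$. We also differentiate the $h'$ block of \eqref{heq} along $Y$. Writing $\Delta^Y_1=\nabla^*\nabla-1$ for the Hodge Laplacian on $1$-forms on $Y$, we obtain
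\begin{equation}\label{omega}
(\partial_t+L)w=O(\delta\vartheta_0),\qquad(\partial_t+L_2+\Delta_1^Y)d^Y\gamma=O(\delta\vartheta_0).
\end{equation}
The right-hand sides are linear in $\omega,\nabla\omega,\nabla^2\omega$, with coefficients which are $O(\delta)$ in every $C^j$ norm. No third derivative of $w$ occurs, because the principal part of \eqref{heq} is scalar. Interior estimates and Lemma \ref{tent}(a) therefore give $\varrho\lesssim\eps+\norm\omega_{T^{\infty,2}}$.

By Lemma \ref{kernels}(d), the semigroups in \eqref{omega} have exponentially decaying mass and are damped, the second one after composition with $1-\Pi_B$. The same holds for $e^{-\tau L}(1-\Pi_B)$ on the block of $h'$. We apply Lemma \ref{tent}(b) to \eqref{omega}, and to \eqref{heq}, where $|\mathcal N(h)|\lesssim\delta^2$. This gives
\begin{equation}\label{step3}
\varrho\lesssim\eps+\delta\varrho+\norm{\Pi_Bd^Y\gamma}_{T^{\infty,2}},\qquad\delta\lesssim\eps+\delta^2+\norm{\Pi_Bh'}_\infty .
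\end{equation}

\smallskip\noindent\textbf{Step 3(ii)} (The neutral component).
We claim that on each slice
\begin{equation}\label{slice}
(\partial_t-\Delta_Y)\gamma=\varphi\gamma+\Lie_\Xi\gamma+O(\vartheta_0^2),
\end{equation}
where the function $\varphi$ and the vector field $\Xi$ on $\Hy^2$ are bounded with all their derivatives.

Fix $(t,y_0)$, and let $g_1=\gamma(t,y_0)+\gb_Y$ and $k=g(t)-g_1$. On the slice $y=y_0$, the $2$-jet of $k$ is $O(\vartheta_0)$. Hence $\mathcal D(g)=\mathcal D(g_1)+d\mathcal D(g_1)k+O(\vartheta_0^2)$ there. The Ricci tensor of a surface is pure trace, so the slice block of $\mathcal D(g_1)$ has the form $\varphi\gamma+\Lie_\Xi\gamma$. Next, $d\mathcal D(g_1)k$ is the sum of the Lichnerowicz Laplacian of $k$ for $g_1$, of $-2k+\Lie_{W(g_1)}k$, and of a Lie derivative of $g_1$. The field $W(g_1)$ is tangent to the slices and independent of $y$, and the slice block of $k$ vanishes identically for $y=y_0$. So only $\Delta_Y\gamma$ and a Lie derivative of $\gamma$ remain in this block. This proves \eqref{slice}.

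Let $v(t,x,y)=\Phi_x(\gamma(t,y))$, with $\Phi_x$ from Lemma \ref{bers}. Its differential annihilates the first two terms on the right of \eqref{slice}. Let $\kappa*$ denote convolution in $x$ with the integrable kernel $e^{-3d(x,x')/2}$. The chain rule and Lemma \ref{bers} give
\begin{gather*}
|(\partial_t-\Delta_Y)v|\lesssim\kappa*\vartheta^2,\\
|\Pi_Bd^Y\gamma|\lesssim|d^Yv|+\delta\,\kappa*\vartheta,\qquad|\Pi_Bh'|\lesssim|v|+\delta^2 .
\end{gather*}
Since $\kappa*$ commutes with $P_\tau$, it is bounded on $T^{\infty,1}$ and on $T^{\infty,2}$. Lemma \ref{tent}(c) gives $\norm v_\infty+\norm{d^Yv}_{T^{\infty,2}}\lesssim\eps+\varrho^2$. Inserting these bounds in \eqref{step3} proves \eqref{apriori}.
\end{proof}

\section{Technical results}\label{sec:tech}

\begin{Lemma}\label{tent}
\begin{itemize}
\item[(a)] Let $a_\tau\ge0$ be invariant kernels whose mass is integrable in $\tau$. Then $f\mapsto\int_0^ta_\tau f(t-\tau)\,d\tau$ is bounded on $T^{\infty,1}$.
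\item[(b)] If $(J_\tau)$ is damped, then $f\mapsto\int_0^tJ_\tau f(t-\tau)\,d\tau$ is bounded on $L^\infty$ and on $T^{\infty,2}$.
\item[(c)] If $U$ is a bounded solution of $(\partial_t-\Delta_*)U=F$ with bounded derivatives, then
\[
\norm U_\infty+\norm{\nabla_*U}_{T^{\infty,2}}\lesssim\norm{U(0)}_\infty+\norm F_{T^{\infty,1}}.
\]
\end{itemize}
The constants are independent of $t_*$.
\end{Lemma}

\begin{proof}
Invariant kernels on a symmetric space commute with $P_\tau$. So the operator in (a) commutes with $f\mapsto\int_0^tP_{t-s}f(s)\,ds$, and (a) follows from its boundedness on $L^\infty$.

In (b), the $L^\infty$ bound is clear. The Cauchy--Schwarz inequality gives $|J_\tau f|^2\lesssim\tau^{-1/2}e^{-c\tau}q_\tau(|f|^2)$. Applying it again in $\tau$, we get
\[
\Big|\int_0^tJ_\tau f(t-\tau)\,d\tau\Big|^2\lesssim\int_0^te^{-c\tau/2}q_\tau(|f(t-\tau)|^2)\,d\tau ,
\]
and (a) applies.

In (c), the bound for $U$ is Duhamel's formula. The same formula for $(\partial_t-\Delta_*)|U|^2=2\langle U,F\rangle-2|\nabla_*U|^2$ gives
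\[
2\norm{\nabla_*U}_{T^{\infty,2}}^2\le\norm U_\infty^2+2\norm U_\infty\norm F_{T^{\infty,1}}.\qedhere
\]
\end{proof}

In the next two lemmas, $Z$ is a single real or complex hyperbolic space of dimension $n\ge3$, with maximal sectional curvature $-1$. Rescaling a factor only changes constants.

We identify $Z$ with the group $S=N\rtimes\R_+$. Its Lie algebra is $\R e_0\oplus\fv\oplus\fz$, and that of $N$ is $\fv\oplus\fz$. In the real case, $\fz=0$ and we put $J=0$. In the complex case, $J$ is the complex structure and $\fz$ is spanned by $e_*=Je_0$. For $\xi,\xi'\in\fv$,
\[
[e_0,\xi]=-\xi,\qquad[e_0,e_*]=-2e_*,\qquad[\xi,\xi']=-2\langle J\xi,\xi'\rangle e_* .
\]
The $e_a$ form an orthonormal basis of $\fv\oplus\fz$ adapted to this splitting. They are divergence-free, and $e_*=-\frac12[\xi,J\xi]$ for unit $\xi\in\fv$. Put $Q=\dim\fv+2\dim\fz$.

On left-invariant fields, $\nabla_{e_0}=0$ and $\nabla_{e_a}$ is a skew matrix $A_a$. For $\xi\in\fv$,
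\[
A_\xi\eta=\langle e_0,\eta\rangle\xi-\langle\xi,\eta\rangle e_0+\langle Je_0,\eta\rangle J\xi-\langle J\xi,\eta\rangle Je_0 ,
\]
while $A_*$ equals $J$ on $\fv$ and $2J$ on $\fv^\perp$. Regarding tensors as symmetric matrices, we have \eqref{Lframe} with
\begin{gather*}
\Delta=e_0^2+Qe_0+\sum e_a^2,\qquad\Gamma_ah=[A_a,h],\\
V=-\sum\Gamma_a^2-2\Ro,\qquad\Ro h=h-(\tr h)I+3JhJ .
\end{gather*}
Let $\ft$ consist of the symmetric matrices supported on $\fv\times\fv$ which are trace-free in the real case, and anticommute with $J$ in the complex case. The next lemma is known (cf. \cite{Koiso,Biq,B1,B2}), and we recall the computation.

\begin{Lemma}\label{algebra}
We have $V\ge0$, $\ker V=\ft$, and $\Gamma_\xi\ft\subset\ft^\perp$ for $\xi\in\fv$. Moreover $L\ge1$ on $L^2(Z)$.
\end{Lemma}

\begin{proof}
In the real case, multiplying out gives
\[
V(h_{00},h_{0\fv},h_{\fv\fv})=\big(2(n-1)h_{00},\ nh_{0\fv},\ 2(\tr h_{\fv\fv})I\big).
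\]
In the complex case, $\Ro\le-2$ on matrices commuting with $J$, so $V\ge4$ there. On matrices anticommuting with $J$, we have $\Ro=4$. These split into the blocks $\fv^\perp\times\fv^\perp$, $\fv^\perp\times\fv$ and $\ft$. Each block is preserved by $V$, since $V$ commutes with the rotations $e^{\theta J}$ of $\fv$. On these blocks $-\Gamma_*^2$ equals $16$, $9$ and $4$. So $V\ge1$ on the first two. For $h\in\ft$, we have $|\Gamma_\xi h|^2=2|h\xi|^2+2|hJ\xi|^2$, which sums to $4|h|^2$ over a basis of $\fv$. Thus $V=0$ on $\ft$.

The matrix $A_\xi$ exchanges $\fv$ and $\fv^\perp$, which gives $\Gamma_\xi\ft\subset\ft^\perp$. Finally, Koiso's formula on an Einstein manifold (\cite{Koiso}; \cite{Besse}, Chapter 12) gives
\begin{equation}\label{koiso}
\langle Lh,h\rangle_{L^2}\ge\langle(\lambda-\Ro)h,h\rangle_{L^2}.
\end{equation}
Here $\lambda=n-1$ and $\Ro\le1$ in the real case, and $\lambda=n+2$ and $\Ro\le4$ in the complex case.
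\end{proof}

\begin{Lemma}\label{rankone}
On $Z$, the mass of $e^{-\tau L}$ is bounded and that of $e^{-\tau L}\Pi^\perp$ is $\lesssim e^{-c\tau}$. The families $e^{-\tau L}\Pi^\perp$, $e^{-\tau L}e_a$ and $e^{\tau\Delta}e_a$ are damped.
\end{Lemma}

The first assertion also follows from the analysis in \cite{B1}. Our proof gives all of them together.

\begin{proof}
Write points of $S$ as $z=(\exp(x+se_*),y)$ with $x\in\fv$, $y>0$ and $e_0=-y\partial_y$. Let $r$ be the distance to the identity. Then $y$ is a character and $e^{\tau\Delta}y^\beta=e^{-\beta(Q-\beta)\tau}y^\beta$. For $0\le\beta<Q/2$, the mean of $y^\beta$ on the sphere of radius $r$ is a spherical function, and is comparable to $e^{-\beta r}$ (\cite{Hel}, Chapter IV).

Let $K_\tau(z,z')$ be the kernel of $e^{-\tau L}$ in the frame. The functions $k_\tau=|K_\tau|$ and $q_\tau=|K_\tau|+|\nabla_zK_\tau|+|\nabla_{z'}K_\tau|$ are radial. For $0\le\beta<Q/2$, the norm of $e^{-\tau L}$ on $y^\beta L^\infty$ is therefore comparable to $\int k_\tau e^{-\beta r}$. Call $\beta$ good if this is $\lesssim e^{-c\tau}$ for some $c>0$. The Gaussian bounds for $\tau\le1$ and the semigroup law give $\int q_\tau e^{-\beta r}\lesssim\tau^{-1/2}e^{-c\tau}$ for good $\beta$.

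Exponents close to $Q/2$ are good. Indeed, Kato's inequality bounds $k_\tau$ by $e^{C\tau}$ times the scalar heat kernel. Since $\Delta\cosh r\le C\cosh r$, this gives $\int_{r>A\tau}k_\tau\lesssim e^{-\tau}$ for a large fixed $A$. For $\tau\ge1$, Lemma \ref{algebra} gives $\norm{k_\tau}_2\lesssim e^{-\tau}$. Spheres have area $\lesssim e^{Qr}$, so
\[
\int_{r\le A\tau}k_\tau e^{-\beta r}\lesssim\tau^{1/2}e^{-\tau}e^{(Q/2-\beta)A\tau}.
\]

We now lower the exponent. The kernel of $e^{-\tau L}e_a$ is $-e_a^{z'}K_\tau$. As $K_\tau$ depends only on $z^{-1}z'$, this is also the derivative of $K_\tau$ in $z$ along the left-invariant field $\Ad(z^{-1}z')e_a$. It is thus bounded by $Cq_\tau\,b(z^{-1}z')$, where
\[
b(z)=\min(1,|\Ad(z)e_a|)\lesssim\min\big(1,y(1+|x|)\big).
\]
The map $z\mapsto(x,y)$ is $1$-Lipschitz into the upper half-space model of real hyperbolic space, so $|x|^2\le2y\cosh r$. Fix $0\le\beta<Q/2$ and put $\alpha(\beta)=\alpha=\min(1,(Q-2\beta)/4)$. Then
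\[
b\,y^\beta\lesssim y^{\beta+\alpha}+e^{\alpha r/2}y^{\beta+3\alpha/2}.
\]
Since $\beta+3\alpha/2<Q/2$, the spherical mean of the right-hand side is $\lesssim e^{-(\beta+\alpha)r}$. Hence, if $\beta+\alpha$ is good,
\begin{equation}\label{gain}
\norm{e^{-\tau L}e_a}_{y^\beta L^\infty\to y^\beta L^\infty}\lesssim\tau^{-1/2}e^{-c\tau}.
\end{equation}
By \eqref{Lframe},
\begin{equation}\label{duh}
e^{-\tau L}=e^{-\tau V}e^{\tau\Delta}+2\sum_a\int_0^\tau e^{-(\tau-s)L}e_a\,\Gamma_ae^{-sV}e^{s\Delta}\,ds .
\end{equation}
As $V\ge0$, it follows that $\beta$ is good if $\beta>0$ and $\beta+\alpha(\beta)$ is good.

The sequence $\beta_0=0$, $\beta_{j+1}=\beta_j+\alpha(\beta_j)$ increases to $Q/2$. By descending induction $\beta_1$ is good, so \eqref{gain} holds for $\beta=0$. Then \eqref{duh} shows that $e^{-\tau L}$ has bounded mass, so $q_\tau$ has mass $\lesssim1+\tau^{-1/2}$. As $e^{-sV}\Pi^\perp$ decays exponentially, \eqref{duh} also gives the bound for $e^{-\tau L}\Pi^\perp$. For $e^{\tau\Delta}$ every $\beta\in(0,Q/2)$ is good, and the proof of \eqref{gain} applies.
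\end{proof}

\begin{Lemma}\label{kernels}
\begin{itemize}
\item[(a)] On $1$-forms on a symmetric space of noncompact type, $e^{-\tau\nabla^*\nabla}$ has mass $\lesssim e^{-c\tau}$.
\item[(b)] On $\Hy^2$, the projection $\Pi_B$ has finite mass, and $e^{-\tau L_2}(1-\Pi_B)$ has mass $\lesssim e^{-(1+c)\tau}$.
\item[(c)] In Step 2, $e^{-\tau L}\Pi^\perp$ and $e^{-\tau L}e_a$ are damped, and the first has mass $\lesssim e^{-c\tau}$.
\item[(d)] In Step 3, the following are damped and have mass $\lesssim e^{-c\tau}$: $e^{-\tau L}$ on the blocks of $w$, $e^{-\tau L}(1-\Pi_B)$ on the block of $h'$, and $e^{-\tau(L_2+\Delta_1^Y)}(1-\Pi_B)$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Let $K_\tau$ be the kernel and $p_\tau$ the scalar heat kernel, so that $|K_\tau|\le p_\tau$. The mass is submultiplicative. By homogeneity it suffices to show $|K_1(z,z)|<p_1(z,z)$. Otherwise there is a unit covector $\xi$ such that $f=K_\tau(\cdot,z)\xi$ satisfies $|f|=p_\tau$ at $(1,z)$. Near this point,
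\[
(\partial_\tau-\Delta)|f|=-|f|\,|\nabla(f/|f|)|^2 .
\]
By the strong maximum principle, $f/|f|$ is locally parallel. This contradicts $\Ric<0$.

(b) On pure trace tensors, $L_2=-\Delta+2$ and $\Pi_B=0$. On trace-free tensors, the Weitzenb\"ock formulas are
\begin{equation}\label{weitz}
L_2=2\dv^*\dv,\qquad2\dv\dv^*=\nabla^*\nabla+1 .
\end{equation}
Therefore $e^{-\tau L_2}-\Pi_B=2\int_\tau^\infty\dv^*e^{-s(\nabla^*\nabla+1)}\dv\,ds$. For $\tau\ge1$, the claim follows from (a), the semigroup law and the Gaussian bounds. Taking $\tau=1$ bounds the mass of $\Pi_B$, and this settles $\tau\le1$.

(c), (d) We use the linear estimate from which Theorem 1.1 of \cite{B1} is deduced (\cite{B1}, Sections 4--6): \emph{if $Y$ has no real or complex hyperbolic factor, the heat kernel of its Einstein operator has mass $\lesssim e^{-c\tau}$.}

On a product, $L$ preserves the blocks of a symmetric tensor. On a diagonal block, $e^{-\tau L}$ is the Einstein semigroup of that factor, tensored with scalar heat semigroups. On a mixed block $\Ro=0$, and $e^{-\tau L}$ is a tensor product of two semigroups as in (a) and of scalar ones. All these kernels have invariant norm and bounded mass.

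The mixed blocks and the $YY$ block thus have exponentially decaying mass. So do the derivatives of their kernels, up to a factor $\tau^{-1/2}$. On the block of $Z_j$, Lemma \ref{rankone} handles $\Pi^\perp$ and the fields $e_a$ of $Z_j$. The fields of the other factors fall on a scalar heat semigroup, and are handled by the same lemma. This proves (c). For (d), use (b) and the fact that $e^{-\tau\Delta_1^Y}$ has mass at most $e^\tau$.
\end{proof}

\begin{Lemma}\label{structure}
On $X=Z\times Y$ there is a smooth pointwise change of unknown $g=\Theta(u)$, with $D$-parallel coefficients, $\Theta(0)=\gb$ and $d\Theta(0)=\mathrm{id}$, such that small constants $u\in\ft$ are stationary and \eqref{RDT} takes the form \eqref{ueq}. The terms $F,G,H^a$ are smooth functions of the $2$-jet of $u$.
\end{Lemma}

\begin{proof}
Consider first one factor. For $v\in\ft$ and $m>0$, let $a$ be the symmetric matrix equal to $1$ on $e_0$, to $me^{v/2}$ on $\fv$ and to $m^2$ on $\fz$. It is a Lie algebra automorphism, since $e^{v/2}Je^{v/2}=J$ on $\fv$. The left-invariant metric $a^2$ is the pull-back of $\gb$ by the corresponding automorphism of $S$, so it is Einstein. From the formulas for $\nabla$, its DeTurck field is
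\[
W=\big(m^{-2}\tr_\fv e^{-v}+2m^{-4}\dim\fz-Q\big)e_0 .
\]
This vanishes for a unique $m=m(v)$, which is smooth and satisfies $m(v)=1+O(|v|^2)$. On $X$, let $a_v$ be the direct sum of these matrices and of the identity of $TY$. For $v=\Pi u$ and $w=\Pi^\perp u$, define
\[
\Theta(u)=a_v(I+w)a_v .
\]
Then $d\Theta(0)=\mathrm{id}$, and $\Theta(v)$ is stationary for constant $v$.

Put $\zeta=(w,Du,D^2u)$. The right-hand side of the equation for $u$ is a smooth function of $(v,\zeta)$ which vanishes for $\zeta=0$. Thus
\[
\partial_tu=\Lambda(v)\zeta+O(|\zeta|^2).
\]
Here $\Lambda(v)$ is the linearised operator at the constant solution $v$, and $\Lambda(0)=-L$. Set $G=\Pi^\perp(\Lambda(v)-\Lambda(0))\zeta$. It remains to study $\Pi(\Lambda(v)-\Lambda(0))$.

Let $N$ be the product of the horospherical groups. We claim that $\Pi\Lambda(v)\dot u=\Delta\dot v$ for every $N$-invariant section $\dot u=\dot v+\dot w$. We have $d\Theta(v)\dot u=a_vka_v$, where
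\[
k=\dot w+\dot aa_v^{-1}+a_v^{-1}\dot a,\qquad\dot a=da_v(\dot v).
\]
So $\Pi k=\ell_v(\dot v)$, with $\ell_v$ a constant invertible map of $\ft$. The tensor $a_vka_v$ is the pull-back of $k$ by the automorphism. The Ricci tensor is natural and $W(\Theta(v))=0$. Hence the linearised equation is
\[
\partial_tk=-Lk+\Lie_\Xi\gb
\]
for some $N$-invariant vector field $\Xi$. For such a field, the formula for $A_\xi$ shows that $\Lie_\Xi\gb$ is a multiple of the identity on each $\fv_j\times\fv_j$. So $\Pi\Lie_\Xi\gb=0$. Also $e_ak=0$, so $\Pi Lk=-\Delta\Pi k$ by \eqref{Lframe}. Applying $\ell_v^{-1}\Pi$ proves the claim.

Thus $\Pi(\Lambda(v)-\Lambda(0))$ annihilates $N$-invariant sections. Commuting the $e_a$ to the left, we find that $\Pi(\Lambda(v)-\Lambda(0))\zeta$ is a sum of terms
\[
c(v)e_av,\qquad c(v)e_aw,\qquad c(v)e_aDu,\qquad\text{with }c(0)=0 .
\]
The automorphism equal to $-1$ on $\fv_j$ and to $1$ on its complement is an isometry. It commutes with $\Theta$ and fixes $\ft$ pointwise. It changes the sign of $e_av$ for $e_a\in\fv_j$, so these terms do not occur. For $e_a\in\fz_j$, the field $e_a$ is a commutator, and $c(v)e_av$ is a sum of terms of the third kind. Finally, for $f=w$ or $f=Du$,
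\[
c(v)e_af=e_a\big(c(v)f\big)-\big(dc(v)e_av\big)f .
\]
We put $c(v)f$ into $H^a$ and the last term into $F$.
\end{proof}

For a tensor $k$ on $\Hy^2$, write $k^\sharp(x)=\sup_{B(x,1)}|k|$.

\begin{Lemma}\label{bers}
For $x\in\Hy^2$ there is a smooth complex-valued function $\Phi_x$ on the metrics $\gamma$ with $\norm{\gamma-\gb}_\infty\le\delta$, $\delta$ small, such that $\Phi_x(\gb)=0$ and the following hold.
\begin{itemize}
\item[(a)] $|d\Phi_x(\gb)k|=c_0|\Pi_Bk(x)|$, with $c_0>0$.
\item[(b)] We have $|d\Phi_x(\gamma)k|\lesssim\kappa*k^\sharp(x)$, and
\[
|(d\Phi_x(\gamma)-d\Phi_x(\gb))k|\lesssim\delta\,\kappa*k^\sharp(x),\qquad|d^2\Phi_x(\gamma)(k,k)|\lesssim\kappa*(k^\sharp)^2(x).
\]
\item[(c)] $d\Phi_x(\gamma)(\varphi\gamma+\Lie_\Xi\gamma)=0$ if $\gamma,\varphi,\Xi$ are bounded with all their derivatives.
\end{itemize}
\end{Lemma}

\begin{proof}
Identify $\Hy^2$ with the unit disc $\mathbb D$ by an isometry which sends $x$ to $0$ and depends smoothly on $x$. Write $\gamma$ as a multiple of $|dz+\mu\,d\bar z|^2$, and extend $\mu$ by zero. Let
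\[
f=z+\Phi_xz^{-1}+O(z^{-2})
\]
be the principal solution of $f_{\bar z}=\mu f_z$ (\cite{AIM}, Chapter 5). Up to a constant, $\Phi_x$ is the value at $\infty$ of the Bers embedding. With $\mathcal S$ the Beurling transform,
\[
f_{\bar z}=(1-\mu\mathcal S)^{-1}\mu,\qquad f_z=1+\mathcal Sf_{\bar z},\qquad\Phi_x=\frac1\pi\int_{\mathbb D}f_{\bar z}.
\]
The Neumann series converges in $L^2$ and in $L^8$, and $\norm{f_z-1}_8\lesssim\delta$. The operator $\mathcal S$ is symmetric for the bilinear pairing. So the first two derivatives of $\Phi_x$ with respect to $\mu$, in the direction $\nu$, are
\[
\frac1\pi\int_{\mathbb D}\nu f_z^2\qquad\text{and}\qquad\frac2\pi\int_{\mathbb D}\nu f_z\,\mathcal S(1-\mu\mathcal S)^{-1}(\nu f_z).
\]
The second is $\lesssim\int|\nu|^2|f_z|^2$. Cover $\mathbb D$ by hyperbolic balls of radius $1/2$ with bounded overlap. Such a ball $B$ at distance $d$ from $0$ has Euclidean area $\simeq e^{-2d}$. By H\"older's inequality,
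\[
\int_B|f_z|^2\lesssim e^{-3d/2},\qquad\int_B|f_z^2-1|\lesssim\delta e^{-3d/2}.
\]
As $\mu$ is a smooth pointwise function of $\gamma$, summing over $B$ gives (b).

At $\gb$, the differential is $\frac1\pi\int_{\mathbb D}\nu$, where $\nu$ is the Beltrami differential of $k$. This is a fixed multiple of the inner product of $k$ with $dz^2$. The differentials $z^jdz^2$ are orthogonal, so this inner product is a fixed multiple of $\Pi_Bk(0)$. This gives (a).

Conformal changes do not alter $\mu$. The flow $\phi_s$ of $\Xi$ consists of quasiconformal maps at bounded hyperbolic distance from the identity. They extend by the identity outside $\mathbb D$. Then $f\circ\phi_s$ is the principal solution for $\phi_s^*\gamma$, and it agrees with $f$ outside $\mathbb D$. This gives (c).
\end{proof}

\section{Instability}\label{sec:inst}

The next proposition is stated for the Ricci flow itself, so it does not depend on a gauge.

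\begin{Prop}\label{inst}
Let $X=\Hy^2\times X_1\times X'$, with $X_1$ a real or complex hyperbolic space of dimension at least $2$. There are a quotient $M$ of $X$ and a free homotopy class $\mathfrak c$ of loops in $M$, of positive minimal $\gb$-length, with the following property. For all $\eta>0$ and $j\in\mathbb N$, there is a complete normalised Ricci flow of bounded curvature on an interval $[0,t_1]$ such that $g(0)$ has bounded derivatives, $\norm{g(0)-\gb}_{C^j}<\eta$, and $\mathfrak c$ contains a loop of $g(t_1)$-length less than $\eta$.
\end{Prop}

This gives the first assertion of Theorem \ref{main}. Indeed, suppose that $X$ is stable. The solution of \eqref{RDT} starting from $g(0)$ has bounded curvature by (L2). By the uniqueness theorem of \cite{CZ}, it differs from our flow by diffeomorphisms isotopic to the identity. It stays close to $\gb$, so the loops in $\mathfrak c$ cannot become short.

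The mechanism is that of the Teichm\"uller harmonic map flow \cite{RT} and of the harmonic Ricci flow on surfaces \cite{BR}: the Hopf differential of a harmonic map moves the conformal structure of its domain.

\begin{proof}
Normalise $\lambda=1$. The factor $X'$ is left unperturbed, and we omit it.

\medskip\noindent\textbf{Step 1} (The model).
On $\mathcal C=\R\times\R/2\pi\mathbb Z$, consider the hyperbolic metrics
\[
g_b=\frac{dr^2}{r^2+b}+(r^2+b)\,d\theta^2,\qquad b>0 .
\]
The area form is $dr\,d\theta$, and the circle $r=0$ is the shortest noncontractible loop, of length $2\pi\sqrt b$. It defines $\mathfrak c$. The tensor
\[
q_b=\partial_bg_b=d\theta^2-(r^2+b)^{-2}dr^2
\]
is trace-free and divergence-free. The function $\psi_b=\arctan(r/\sqrt b)$ is bounded and harmonic. The quantities $q_b$, $d\psi_b$ and $\partial_b\psi_b$ are $O((1+|r|)^{-1})$, together with their covariant derivatives and their derivatives in $b$. So they belong to every Sobolev space $H^k$.

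If $X_1=\Hy^2$, let $\Sigma$ be a closed hyperbolic surface and $p\ne0$ a trace-free, divergence-free tensor on it. Uniformisation gives a smooth curve $\sigma(\tau)$ of hyperbolic metrics on $\Sigma$ with $\sigma'(0)=p$.

Otherwise, let $\Sigma=X_1=S$, let $0\ne p\in\ft$, and let $\sigma(\tau)=e^{\tau p}$. These metrics are Einstein, and $p$ is again trace-free and divergence-free. In this case we consider only $S$-invariant tensors, and integrate only over $\mathcal C$.

In both cases $M=\mathcal C\times\Sigma$ and $\gb=g_1+\sigma(0)$, and the Einstein operator of $\Sigma$ annihilates $p$. All tensors are taken invariant under the group $O(2)$ acting on $\theta$. Fix $b_0\in(0,1)$ and a large even integer $k$. From now on $b\in[b_0/2,1]$, and constants may depend on $b_0$ and $k$.

Let $L_b$ be the Einstein operator of $g_b+\sigma(0)$. It is self-adjoint on our $L^2$ space. We claim that $\ker L_b=\R q_b$, and that $L_b\ge c>0$ on the orthogonal complement. The field $r\partial_r$ has divergence $1$ and length at most $1$, so $-\Delta_{\mathcal C}\ge1/4$. The Einstein operator of $\Sigma$ is nonnegative, by \eqref{weitz} or Lemma \ref{algebra}. With Kato's inequality, this gives $L_b\ge1/4$ on the mixed block and on the $\Sigma\Sigma$ block. On the $\mathcal{CC}$ block, $L_b=L_2-\Delta_\Sigma$, where the second term is absent if $\Sigma=S$, and has a spectral gap otherwise. By \eqref{weitz}, $L_2\ge1$ off its kernel. This kernel consists of real parts of holomorphic quadratic differentials, and the $O(2)$-invariant ones are the multiples of $q_b$. The claim follows.

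We use the norm $\norm h_b=\norm{(1+L_b)^{k/2}h}_2$. It is equivalent to the $H^k$ norm and depends on $b$ in a Lipschitz way.

\medskip\noindent\textbf{Step 2} (An approximate solution).
For small $\eps>0$, put
\[
\hat g_b=g_b+\sigma(\eps\psi_b),\qquad E_b=-2(\Ric_{\hat g_b}+\hat g_b).
\]
The tensor $E_b$ is a smooth function of $\eps\psi_b$, $\eps\,d\psi_b$ and $\eps\nabla^2\psi_b$, and vanishes when the last two vanish. As $\psi_bp$ is trace-free and divergence-free, the derivative of $E_b$ in $\eps$ at $0$ is $-L_b(\psi_bp)=0$. Hence $\norm{E_b}_b\le C_0\eps^2$.

The formula for the Ricci tensor of a fibre metric $\sigma=\sigma(\eps\psi_b)$ varying over $\mathcal C$ gives
\[
E_b|_{\mathcal{CC}}=\nabla^2_{\mathcal C}\log\det\sigma+\tfrac12\tr\big(\sigma^{-1}d_{\mathcal C}\sigma\otimes\sigma^{-1}d_{\mathcal C}\sigma\big).
\]
The Hessian is orthogonal to $q_b$, by integration by parts. The second term is $\frac12\eps^2|p|^2d\psi_b\otimes d\psi_b+O(\eps^3|d\psi_b|^2)$. Since $\langle d\psi_b\otimes d\psi_b,q_b\rangle=-b(r^2+b)^{-2}<0$, we obtain
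\begin{equation}\label{drift}
\frac{\langle E_b,q_b\rangle}{\norm{q_b}_2^2}=-m(b)\eps^2+O(\eps^3),
\end{equation}
with $m$ continuous and positive.

\medskip\noindent\textbf{Step 3} (Iteration).
Let $K=2C_0/(1-e^{-c})$. Say that a metric $g$ is in position $b$ if
\[
g=\hat g_b+\alpha q_b+h_\perp,\qquad h_\perp\perp q_b,\qquad\norm{h_\perp}_b\le K\eps^2,\qquad|\alpha|\le\eps^{5/2}.
\]
Let $g$ be in position $b\in[b_0,1]$. Run the Ricci--DeTurck flow from $g$ for unit time, with background metric $\hat g_b$. This background is within $O(\eps)$ of $g_b+\sigma(0)$ in every $C^j$ norm. So $h=g-\hat g_b$ solves
\[
\partial_th+L_bh=E_b+\mathcal R(h),\qquad\norm{\mathcal R(h)}_{H^{k-1}}\lesssim(\eps+\norm h_{H^k})\norm h_{H^{k+1}},
\]
and $\mathcal R$ satisfies the corresponding Lipschitz bound. For small $\eps$, the contraction principle in $C([0,1];H^k)\cap L^2(0,1;H^{k+1})$ gives a solution of size $O(\eps^2)$, with
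\[
h(1)=e^{-L_b}h(0)+\int_0^1e^{-sL_b}E_b\,ds+O(\eps^3)\quad\text{in }H^k .
\]
By Step 1 and \eqref{drift}, $h(1)=\alpha_1q_b+h_1$, where $h_1\perp q_b$ and
\[
\alpha_1=-m(b)\eps^2+O(\eps^{5/2}),\qquad\norm{h_1}_b\le(e^{-c}K+C_0)\eps^2+O(\eps^3).
\]
Put $b'=b+\alpha_1$. Since $\partial_b\hat g_b=q_b+O(\eps)$ and $\partial_b^2\hat g_b=O(1)$ in $H^k$, we have $g(1)=\hat g_{b'}+h_1+O(\eps^3)$. Passing from $b$ to $b'$ changes the norm and the projection by a relative error $O(\eps^2)$. As $e^{-c}K+C_0<K$, the metric $g(1)$ is in position $b'$ if $\eps$ is small.

Start from $g(0)=\hat g_1$ and iterate. Each step decreases $b$ by an amount comparable to $\eps^2$. After $O(\eps^{-2})$ steps we reach $b<b_0$, and the circle $r=0$ then has length at most $2\pi\sqrt{b_0}\,(1+O(\eps))$. The DeTurck fields are bounded with their derivatives. Pulling back by their flows joins the pieces into one complete Ricci flow of bounded curvature, and preserves $\mathfrak c$. It remains to choose first $b_0$ and then $\eps$ small.
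\end{proof}

\section{Comments}

We first indicate why the dichotomy has this form. Cusp deformations diffuse in all the variables of $X$, and their gradients belong to the tent space of the full heat kernel. The conformal structure of a factor $\Hy^2$ diffuses only in the other variables. If another factor has a neutral mode, that mode can vary harmonically along $\Hy^2$. Its gradient then forces the conformal structure at a constant rate, as in \eqref{drift}.

Second, stability leads to convergence on quotients of finite volume. Let $X$ be a product of real or complex hyperbolic spaces of dimension at least $3$, and let $M$ have finite volume. Then $\Ro<\lambda$, so \eqref{koiso} gives $\langle Lh,h\rangle\gtrsim\norm h_{H^1(M)}^2$. One integration by parts in \eqref{heq} gives $|\langle\mathcal N(h),h\rangle|\lesssim\norm h_\infty\norm h_{H^1}^2$. By Theorem \ref{main}, $\norm{h(t)}_2$ decays exponentially when $\norm{g_0-\gb}_\infty$ is below a threshold depending only on $X$. By (L2), the flow converges to $\gb$ smoothly on compact sets. This covers complex hyperbolic manifolds with cusps. For real hyperbolic manifolds, it removes the dependence of the threshold on the manifold in \cite{B2}.

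Finally, we mention what is not proved here. In the stable case we do not characterise the initial metrics for which the flow converges, which is the other half of Question 1.5 in \cite{B1}. In the unstable case our examples have infinite volume, and we do not know whether every small perturbation still flows for all time.

\end{document}
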